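# Minimax rates for heterogeneous principal causal effects over arbitrary function classes

Claude

*Autonomous unpublished manuscript*

## Abstract

We determine how accurately a conditional principal causal effect, and in particular a conditional average treatment effect, can be estimated in mean square when only the metric entropies of the relevant function classes are specified. Let $\alpha_m$ and $\beta_m$ be radii at which the propensity class and the control outcome class can be covered by $2^m$ balls. Up to logarithms, the worst-case minimax risk is the oracle regression rate plus the maximum over $m\le n$ of the product of the two smallest of $\alpha_m$, $\beta_m$ and $\sqrt{m/n}$. If the propensity, outcome and effect classes have radii $m^{-a}$, $m^{-b}$ and $m^{-c}$, the rate up to constants is
$$
n^{-c/(1+2c)}+n^{-(a+b)/(1+2\min(a,b))}.
$$
This gives a necessary and sufficient entropy condition for oracle efficiency. The second term is polynomially smaller than the usual product of nuisance rates whenever $a\neq b$. One estimator attains these rates for every covariate distribution, adaptively over nested libraries of classes, without knowing which nuisance function is simpler. The lower bound holds in a randomized trial with noncompliance.

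**Keywords:** Complier effects; Double robustness; Effect heterogeneity; Metric entropy; Minimax rates; Principal stratification

## 1 Introduction

This paper develops a minimax theory for heterogeneous causal effects that does not rely on smoothness. The effect and the two nuisance functions may belong to any bounded function classes. We find the best error bound that can be stated in terms of the sizes of those classes, and we construct an estimator that attains it.

A program may appear to work better in one group because that group engages more, or because the program does more for those who engage. Zhang, Doss and Huling (2026) separate these explanations through conditional principal causal effects (CPCEs), which are conditional effects within the strata of Frangakis and Rubin (2002). Under principal ignorability (Ding and Lu, 2017; Jiang, Yang and Ding, 2022), they show that each CPCE is a regression contrast within an observed subset. Their subset estimator has an error equal to an oracle term plus a product of two nuisance errors. One nuisance function is a subset propensity score, which is unknown even in a randomized trial. Their rates assume smoothness, and they ask for a theory under weaker conditions.

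The same question arises for the conditional average treatment effect (CATE). Product bounds are available for the R-learner and the DR-learner (Nie and Wager, 2021; Kennedy, 2023). Foster and Syrgkanis (2023) give entropy conditions that are sufficient for oracle rates over general classes. Minimax rates are known in Hölder models (Gao and Han, 2020; Kennedy et al., 2024; Hou and Li, 2026; Liu and Neykov, 2026), and Kim (2026) obtains oracle rates without a propensity model in reproducing kernel Hilbert spaces. These arguments use the geometry of the particular classes. To our knowledge, the optimal dependence on the three entropies has not been determined.

More is known for scalar targets. The product rate is optimal when only the errors of two given nuisance fits are known (Balakrishnan, Kennedy and Wasserman, 2023; Jin and Syrgkanis, 2024). It can be improved by balancing over a function class (Bradic et al., 2019; Hirshberg and Wager, 2021). The closest results to ours are those of Gu et al. (2026) and Gu (2026), who obtain such improvements for generic classes, with lower bounds in the partially linear model.

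Our main result, Theorem 3.1, gives the worst-case minimax risk for any three entropy profiles, up to logarithms. For polynomial profiles it gives the exact rate and the exact region of oracle efficiency. It also shows that the scalar theory does not carry over to functions. When the nuisance classes have dimension $D$, a scalar target pays about $D/n$ for them, while a heterogeneous effect can be forced to pay $\sqrt{D/n}$.

The estimator builds on several existing ideas. Its nuisance fits satisfy moment constraints, as in the Dantzig selector (Candès and Tao, 2007) and multiaccuracy (Hébert-Johnson et al., 2018). Following Gu (2026), we match moments from one fold with fitted values on the covariates of the other. We then test the orthogonal moment of Robins, Mark and Newey (1992) over a net, in the manner of Birgé (2006), and choose the resolution by the method of Lepski (1991).

Two further devices handle a function-valued target. Each contrast between candidate effects defines a sequence of subgroups, and we calibrate within all of them at once. We also refit the outcome regression for each candidate effect, which moves an otherwise uncontrolled bias term into the signal.

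Section 2 gives the model. Section 3 states the minimax rates and their consequences. Section 4 presents the estimator and its error bound, and Section 5 discusses limitations. All proofs are in Section 6.

## 2 Setup

### 2.1 Estimand, notation and assumptions

We observe $n\ge2$ independent copies of $(X,Z,S,Y)$. The covariates are $X\in\mathbb R^d$, the assignment $Z$ and the intermediate variable $S$ are binary, and $Y\in[0,1]$. Let $U=(S(1),S(0))$ be the principal stratum, and fix $u=s_1s_0\in\{00,10,11\}$. The CPCE is
$$
\tau(x)=\mathbb E\{Y(1)-Y(0)\mid U=u,X=x\}.
$$

**Assumption 1 (Identification).**

(i) $Y=Y(Z)$ and $S=S(Z)$.

(ii) Given $X$, the assignment $Z$ is independent of $(Y(0),Y(1),S(0),S(1))$.

(iii) $S(1)\ge S(0)$.

(iv) Given $X$, the mean of $Y(1)$ is the same in strata 10 and 11, and the mean of $Y(0)$ is the same in strata 10 and 00.

Write $\mu_{zs}(x)=\mathbb E(Y\mid Z=z,S=s,X=x)$ and $p_z(x)=\mathbb P(S=1\mid Z=z,X=x)$. Under Assumption 1, $\tau=\mu_{1s_1}-\mu_{0s_0}$ (Zhang, Doss and Huling, 2026, Theorem 2.1).

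Define the observed subset $\mathcal S_u=\{S=s_Z\}$, the subset propensity score $\pi(x)=\mathbb P(Z=1\mid\mathcal S_u,X=x)$, and the control regression $\mu=\mu_{0s_0}$. Conditionally on $\mathcal S_u$,
$$
\mathbb E(Z\mid X)=\pi(X),\qquad \mathbb E(Y\mid X,Z)=\mu(X)+Z\tau(X). \tag{1}
$$

**Assumption 2 (Overlap).** For a known $\kappa\in(0,1/4]$, we have $\mathbb P(U=u)\ge\kappa$ and $\kappa\le\pi\le1-\kappa$.

We measure error within the stratum, using $\|f\|_u^2=\mathbb E\{f(X)^2\mid U=u\}$. Since $\{U=u\}\subset\mathcal S_u$,
$$
\|f\|_u^2\le\kappa^{-1}\,\mathbb E\{f(X)^2\mid\mathcal S_u\}. \tag{2}
$$
When $S=Z$, the subset is the whole population, $\pi$ is the ordinary propensity score and $\tau$ is the CATE. All the results below also hold in that submodel.

### 2.2 Entropy profiles and minimax risk

**Definition 1 (Entropy profile).** Let $\mathcal F$ be a class of functions with values in $[-1,1]$. A nonincreasing sequence $(\eta_m)_{m\ge1}$ in $[0,1]$ is a *profile* of $\mathcal F$ if, for every $m$ and every finitely supported probability measure $Q$, the class is covered by $2^m$ closed $L_2(Q)$ balls of radius $\eta_m$.

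This is uniform entropy, indexed by the size of the cover. We take the centers to have values in $[-1,1]$, and we assume the usual measurability conditions throughout.

Every class has the profile $\eta_m\equiv1$, which expresses no assumption. A Hölder ball of order $s$ on the unit cube has $\eta_m=O(m^{-s/d})$. The unit ball of a Hilbert space with a bounded reproducing kernel has $\eta_m=O(m^{-1/2})$. A class of pseudo-dimension $D$ has a profile that decays exponentially in $m/D$.

Let $\Pi$, $\mathcal M$ and $\mathcal T$ be classes with values in $[\kappa,1-\kappa]$, $[0,1]$ and $[-1,1]$, respectively. The model $\mathcal P(\Pi,\mathcal M,\mathcal T)$ consists of all laws satisfying Assumptions 1 and 2 with $\pi\in\Pi$, $\mu\in\mathcal M$ and $\tau\in\mathcal T$. The law of $X$ is unrestricted. For profiles $\alpha,\beta,\gamma$, define
$$
\mathfrak R_n(\alpha,\beta,\gamma)=\sup_{\Pi,\mathcal M,\mathcal T}\ \inf_{\hat\tau}\ \sup_{P\in\mathcal P(\Pi,\mathcal M,\mathcal T)}\big(\mathbb E\|\hat\tau-\tau\|_u^2\big)^{1/2},
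$$
where the outer supremum is over classes with profiles $\alpha$, $\beta$ and $\gamma$, respectively. Estimators may depend on the classes and may be randomized. Thus $\mathfrak R_n$ is the best guarantee that follows from the entropies alone.

## 3 Minimax rates for CPCEs

### 3.1 The general rate

Define
$$
\delta_n=\max_{1\le m\le n}\min\Big\{\gamma_m,\sqrt{m/n}\Big\},\qquad
\Gamma_n=\max_{1\le m\le n}\min\Big\{\alpha_m\beta_m,\ \alpha_m\sqrt{m/n},\ \beta_m\sqrt{m/n}\Big\}.
$$
The first quantity is the classical entropy rate for regression over the effect class (Yang and Barron, 1999). We call it the oracle rate. The second is the cost of the nuisance functions.

**Theorem 3.1.** *There is a constant $C$, depending only on $\kappa$, such that for all profiles $\alpha,\beta,\gamma$ and all $n\ge2$,*
$$
C^{-1}(\delta_n+\Gamma_n)\ \le\ \mathfrak R_n(\alpha,\beta,\gamma)\ \le\ C\Big\{\delta_n+\Gamma_n(\log n)^{3/2}+\sqrt{(\log n)/n}\Big\}.
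$$
*The lower bound holds when $Z$ is a fair coin toss, $Y$ is binary and the law of $X$ is known. The bound $C^{-1}\Gamma_n$ holds even for an effect class with two elements.*

No regularity or ordering of the profiles is needed, so either nuisance class may be the smaller one at any scale. The effect profile and the nuisance profiles enter through separate terms.

The term with index $m$ in $\Gamma_n$ comes from a binary confounder hidden among $2^m$ candidates. The classes allow it to shift the propensity score by $\alpha_m$ and the outcome by $\beta_m$, which creates a spurious effect of order $\alpha_m\beta_m$. The confounder escapes detection if it acts only in a subgroup of about $m/\max(\alpha_m,\beta_m)^2$ units. Multiplying the spurious effect by the square root of that subgroup's probability gives the minimum in $\Gamma_n$.

### 3.2 Polynomial entropy and oracle efficiency

For polynomial profiles the logarithms disappear.

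**Corollary 3.2.** *Let $a,b\ge0$, $c>0$ and $L\ge1$. Take $\alpha_m=\min(1,Lm^{-a})$, $\beta_m=\min(1,Lm^{-b})$ and $\gamma_m=\min(1,Lm^{-c})$. Then*
$$
\mathfrak R_n(\alpha,\beta,\gamma)\asymp n^{-c/(1+2c)}+n^{-\rho},\qquad \rho=\frac{a+b}{1+2\min(a,b)},
$$
*with constants depending only on $(a,b,c,L,\kappa)$. In particular, $\mathfrak R_n$ has the order of the oracle rate if and only if*
$$
\frac{a+b}{1+2\min(a,b)}\ge\frac{c}{1+2c}. \tag{3}
$$
*The same conclusions hold if the nuisance classes are required to be convex.*

The product of the two nuisance regression rates has exponent $a/(1+2a)+b/(1+2b)$. This is the exponent in the pointwise bound of Zhang, Doss and Huling (2026), with $a$ and $b$ equal to smoothness divided by dimension. For $a\le b$,
$$
\rho=\frac{a}{1+2a}+\frac{b}{1+2a},
$$
which is strictly larger whenever $a<b$. The case $b<a$ is symmetric. When $a=b$, condition (3) reads $1/a\le2/c+2$. Apart from its boundary, this is the sufficient condition of Foster and Syrgkanis (2023), which is therefore sharp for nuisance classes of equal complexity.

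The case $a=0$ assumes nothing about the principal scores or the propensity score beyond overlap. The nuisance term is then $n^{-b}$, rather than the regression rate $n^{-b/(1+2b)}$. If $b\ge1/2$, the oracle rate is attained for every $c$. The same holds with the two nuisance functions exchanged.

### 3.3 Limits of rate double robustness

**Corollary 3.3.**

*(i) If $\alpha_m\equiv\bar\alpha$ and $\beta_m\equiv\bar\beta$, then $\Gamma_n=\bar\alpha\bar\beta$.*

*(ii) If $\alpha_m=2^{-m/D_\pi}$ and $\beta_m=2^{-m/D_\mu}$ for positive integers with $D=\min(D_\pi,D_\mu)\le n$, then $\Gamma_n\asymp\sqrt{D/n}$.*

Part (i) covers two given nuisance fits with known uniform errors, and recovers the product bound.

Part (ii) shows that a product of mean-square nuisance rates can be unattainable. If $D_\pi=D_\mu\asymp n^{1/3}$, both nuisance regression rates are $n^{-1/3}$ up to logarithms. Yet for some such classes no estimator of $\tau$ beats $n^{-1/3}$, even when there are only two candidate effects. The reason is that the effect and the nuisance errors can concentrate on the same small subgroup.

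## 4 Estimation and error bounds

### 4.1 Estimation procedure

The inputs are three nested libraries,
$$
\Pi_1\subset\dots\subset\Pi_J,\qquad \mathcal M_1\subset\dots\subset\mathcal M_J,\qquad \mathcal T_1\subset\dots\subset\mathcal T_J,
$$
with a profile for each class. The largest class in a nuisance library may contain all functions with the permitted range. We call the numbers $1,2,4,\dots$ *dyadic*.

Let $\nu$ be the largest dyadic number not exceeding $\kappa n/4$. If $\kappa n/4<8$, or if fewer than $2\nu$ units lie in $\mathcal S_u$, return $\hat\tau=0$. Otherwise, arrange the first $2\nu$ such units into $\nu$ consecutive pairs. In each pair, an independent fair coin sends one unit to fold 1 and the other to fold 2.

For a set $B$ of pairs, let $\mathbb P_{1,B}$ and $\mathbb P_{2,B}$ be the averages over its units in the two folds, and put
$$
\|f\|_B^2=\tfrac12(\mathbb P_{1,B}+\mathbb P_{2,B})f^2.
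$$
This norm does not depend on the coins. We omit $B$ when it contains all the pairs.

Set $\epsilon_K=\sqrt{K/\nu}$. Let $\mathcal K$ contain each dyadic $K\in[\log_2(\nu J),\nu]$ for which some $\mathcal T_l$ has its $K$th profile value at most $\epsilon_K$. Let $\mathcal T^{(K)}$ be the largest such class. These classes increase with $K$. Return zero if $\mathcal K$ is empty, and otherwise carry out Steps 1–4 for each $K\in\mathcal K$.

**Step 1 (Candidates).** Choose $\mathcal N\subset\mathcal T^{(K)}$, with $|\mathcal N|\le2^K$, that approximates every member of $\mathcal T^{(K)}$ within $2\epsilon_K$ in $\|\cdot\|$. Let $\mathcal G=\{t-t':t,t'\in\mathcal N\}$.

**Step 2 (Subgroups and test functions).** For each $g\in\mathcal G$, sort the pairs in decreasing order of the larger of their two values of $|g|$. Call the first $K$ pairs the *head*. Divide the remaining pairs into consecutive *blocks* of sizes $K,2K,\dots,\nu/2$.

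For a block $B$ of size $N$ and a dyadic $m\in[K,N]$, define a set $\mathcal C_m(B)$. It contains zero and, for every class in the two nuisance libraries, the centers of the covers in $\|\cdot\|_B$ with $2^m$ and $2^{m/2}$ balls supplied by Definition 1. The *test functions of level $m$* on $B$ are
$$
\phi=f_1-f_2+f_3-f_4\quad\text{and}\quad\phi=g\,(f_1-f_2+f_3-f_4),\qquad f_i\in\mathcal C_m(B).
$$
All choices in Steps 1 and 2 use only the covariates.

**Step 3 (Nuisance fits).** Say that a function $f$ *fits* a response $V$ if
$$
\big|\mathbb P_{1,B}[V\phi]-\mathbb P_{2,B}[f\phi]\big|\le24\sqrt{m/N}\,\|\phi\|_B \tag{4}
$$
for all the blocks, levels and test functions of Step 2. Choose $\tilde\pi$ that fits $Z$ from the smallest possible class $\Pi_j$. For each $t\in\mathcal N$, choose $\tilde\mu_t$ that fits $Y-Zt(X)$ from the smallest possible class $\mathcal M_k$. These choices do not use the treatments or outcomes in fold 2.

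**Step 4 (Second stage).** When the fits exist, put
$$
T(t,g)=\mathbb P_2\big[(Z-\tilde\pi)(Y-Zt-\tilde\mu_t)\,g\big].
$$
Accept $t$ if $|T(t,g)|\le\Lambda_1\epsilon_K\|g\|$ for every $g\in\mathcal G$. Among the accepted candidates, let $\hat t_K$ be one whose fit $\tilde\mu_t$ lies in the smallest class. If none is accepted, let $\hat t_K$ be any member of $\mathcal N$.

**Step 5 (Resolution).** Return $\hat\tau=\hat t_{\hat K}$, where $\hat K$ is the smallest $K\in\mathcal K$ such that
$$
\|\hat t_K-\hat t_{K'}\|\le2\Lambda_2\epsilon_{K'}\quad\text{for all }K'\in\mathcal K\text{ with }K'\ge K.
$$

Here $\Lambda_1$ is an absolute constant and $\Lambda_2$ depends only on $\kappa$. Both are fixed in Lemma 6.4.

### 4.2 Error of the estimator

For nuisance profiles $\alpha$ and $\beta$, define
$$
\Psi(N)=\sum_{m\le N}\min\big(\alpha_m,\sqrt{m/N}\big)\min\big(\beta_m,\sqrt{m/N}\big),\qquad
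r_n^2=\sum_{N\le n}\frac Nn\,\Psi(N)^2,
$$
where both sums run over dyadic numbers. The quantity $\Psi(N)$ bounds the bias within a subgroup of $N$ units, and $r_n$ combines these biases over subgroup sizes.

**Theorem 4.1.** *For every $(j,k,l)$ and every $P\in\mathcal P(\Pi_j,\mathcal M_k,\mathcal T_l)$, the estimator of Section 4.1 satisfies*
$$
\mathbb E\|\hat\tau-\tau\|_u^2\le C\Big\{\delta_n^2+r_n^2+\frac{\log(nJ)}n\Big\}.
$$
*Here $\delta_n$ and $r_n$ are computed from the profiles of $\Pi_j$, $\mathcal M_k$ and $\mathcal T_l$, and $C$ depends only on $\kappa$.*

The estimator does not use $(j,k,l)$, so the theorem gives a minimax form of double robustness. Suppose each nuisance library contains a working class of polynomial entropy followed by the unrestricted class. The same estimator then has nuisance error of order $n^{-a}$ if only the propensity class is correct, $n^{-b}$ if only the outcome class is correct, and $n^{-\rho}$ if both are correct, in each case up to terms dominated by the oracle rate. By Corollary 3.2, the total error is optimal in all three cases.

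## 5 Discussion

We have determined the mean-square cost of unknown nuisance functions for heterogeneous causal effects in terms of metric entropy. The answer holds for every covariate distribution and can be attained adaptively.

The theory has three limitations. First, the lower bound is a worst case over classes with the given entropy, and the least favorable classes may depend on $n$. Particular classes, including Hölder balls, can permit faster rates. Second, a logarithmic gap remains for general profiles, although there is none for polynomial profiles. Third, the estimator searches over covers and is designed to establish the rate. It remains open whether the rate can be attained efficiently using regression algorithms for the three classes.

## 6 Supplementary Material

Sections 6.1–6.3 analyze the estimator at one resolution. Section 6.4 proves Theorem 4.1, Section 6.5 proves Theorem 3.1, and Section 6.6 proves the corollaries.

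In Sections 6.1–6.3 we condition on there being at least $2\nu$ units in $\mathcal S_u$. The retained units are then independent draws from $P(\cdot\mid\mathcal S_u)$, so (1) applies. In these sections $C$ denotes an absolute constant that may change between lines. On a block of size $N$, write $\sigma_m=\sqrt{m/N}$. We repeatedly use
$$
|\mathbb P_{2,B}[ff']|\le2\|f\|_B\|f'\|_B.
$$

### 6.1 Concentration bounds

Condition on the covariates, the coins and the data in fold 1. By (1), the conditional mean of $T(t,g)$ is
$$
\bar T(t,g)=\mathbb P_2\big[(\pi-\tilde\pi)(\mu-\tilde\mu_t)g+\pi(1-\tilde\pi)(\tau-t)g\big]. \tag{5}
$$

**Lemma 6.1.** *With probability at least $1-C/\nu$, the following hold for all $K\in\mathcal K$, $t\in\mathcal N$ and $g\in\mathcal G$, every block $B$ of $g$, and every test function $\phi$ on $B$, with $m$ denoting its level.*

*(a) For $(V,v)=(Z,\pi)$ and for $(V,v)=(Y-Zt,\ \mu+\pi(\tau-t))$,*
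$$
|\mathbb P_{1,B}[V\phi]-\mathbb P_{2,B}[v\phi]|\le20\sigma_m\|\phi\|_B.
$$

*(b) If $\phi$ is of the first form in Step 2, then $\|\phi\|_B^2\le\mathbb P_{2,B}\phi^2+20\sigma_m\|\phi\|_B$. Also, $\|g\|^2\le\mathbb P_2g^2+20\epsilon_K\|g\|$.*

*(c) Whenever the fits exist, $|T(t,g)-\bar T(t,g)|\le20\epsilon_K\|g\|$.*

*Proof.* Condition on all the covariates, so that the candidates, blocks and test functions are fixed. Let $V$ be any response with $|V|\le2$ and conditional mean $v$.

The quantity $N(\mathbb P_{1,B}[V\phi]-\mathbb P_{2,B}[v\phi])$ is a sum of independent terms, one for each pair. Each term has mean zero because the coin is fair. For a pair with covariates $x$ and $x'$, its absolute value is at most $2|\phi(x)|+2|\phi(x')|$. The squares of these bounds sum to at most $16N\|\phi\|_B^2$. By Hoeffding's inequality, the bound in (a) fails with probability at most $2e^{-12.5m}$.

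For (b), apply the same inequality with $V=v=\phi/2$, and use
$$
\|\phi\|_B^2=\mathbb P_{2,B}\phi^2+\tfrac12(\mathbb P_{1,B}-\mathbb P_{2,B})\phi^2.
$$
The bound for $g$ follows in the same way, using all the pairs and $m=K$.

We now count the events. Since $2^m\ge\nu J\ge8J$, we have $|\mathcal C_m(B)|\le5J2^m\le2^{2m}$. For fixed $K$ and $m\ge K$, there are at most $2^{2K}$ contrasts, $2^K$ blocks per contrast, $2^{8m+1}$ test functions per block and $2^{K+1}$ responses per test function. The total is at most $2^{12m+2}$, so their joint failure probability is at most $8e^{-4m}$. The bounds for $g$ add at most $2^{2K+1}e^{-12.5K}$.

For (c), condition as in (5). The summands of $T(t,g)$ are independent and bounded in absolute value by $2|g(X_i)|$. Hoeffding's inequality gives failure probability at most $2e^{-25K}$ for each of at most $2^{3K}$ pairs $(t,g)$.

Summing over $m\ge K\ge\log_2\nu$ completes the proof. ∎

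### 6.2 Bias within a block

Work on the event of Lemma 6.1, and fix $K\in\mathcal K$ and a block $B$ of $g\in\mathcal G$. Let $N$ be its size and let $\lambda_B$ be the maximum of $|g|$ over its units. Call a function $w$ *calibrated* if
$$
|\mathbb P_{2,B}[w\phi]|\le48\sigma_m\|\phi\|_B
$$
for every test function $\phi$ of every level $m$ on $B$.

For a nuisance class $\mathcal F$ with profile $\eta$, let $m_{\mathcal F}$ be the smallest dyadic $m\ge K$ with $\eta_m\le\sigma_m$. Since $\eta_N\le1$, we have $m_{\mathcal F}\le N$. The second part of the next lemma is a truncated form of the chaining argument of Dudley (1967).

**Lemma 6.2.** *Let $w$ be calibrated, and let $f$ be a difference of two members of a nuisance class $\mathcal F$ in the libraries, with profile $\eta$. Then*
$$
\|f\|_B\le C\big(\sigma_{m_{\mathcal F}}+\|f-w\|_B\big). \tag{6}
$$
*Moreover, for dyadic $K\le m_0\le m_1\le N$,*
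$$
|\mathbb P_{2,B}[wfg]|\le C\lambda_B\Big\{\sigma_{m_0}(\|f\|_B+\eta_{m_0})+\sum_{m_0\le m<m_1}\sigma_m\eta_m+\eta_{m_1}\|w\|_B\Big\}, \tag{7}
$$
*where the sum is over dyadic $m$.*

*Proof.* Approximate both members of $\mathcal F$ by centers of its cover with $2^m$ balls, and let $f_m$ be the difference of these centers. Then $\|f-f_m\|_B\le2\eta_m$.

Take $m=m_{\mathcal F}$. The function $f_m$ is a test function of level $m$. Lemma 6.1(b) and calibration give
$$
\begin{aligned}
\|f_m\|_B^2&\le\mathbb P_{2,B}[wf_m]+\mathbb P_{2,B}[(f_m-w)f_m]+20\sigma_m\|f_m\|_B\\
&\le\big(68\sigma_m+2\|f_m-w\|_B\big)\|f_m\|_B.
\end{aligned}
$$
Together with $\|f-f_m\|_B\le2\sigma_m$, this proves (6).

For (7), write
$$
f=f_{m_0}+\sum_{m_0<m\le m_1}(f_m-f_{m/2})+(f-f_{m_1}).
$$
The function $gf_{m_0}$ is a test function of level $m_0$, with norm at most $\lambda_B(\|f\|_B+2\eta_{m_0})$. Each $g(f_m-f_{m/2})$ is a test function of level $m$, with norm at most $4\lambda_B\eta_{m/2}$. Apply calibration to these terms and Cauchy–Schwarz to the last term, noting that $\sigma_m=\sqrt2\,\sigma_{m/2}$. ∎

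From now on, suppose that $\pi\in\Pi_j$ and $\mu\in\mathcal M_k$, with profiles $\alpha$ and $\beta$, and that $\tau\in\mathcal T^{(K)}$. Choose $t^*\in\mathcal N$ with $\|\tau-t^*\|\le2\epsilon_K$. On every block, $\|\tau-t^*\|_B\le2\sigma_K$, and hence
$$
|\mathbb P_{2,B}[\pi(\tau-t^*)\phi]|\le4\sigma_m\|\phi\|_B. \tag{8}
$$
By Lemma 6.1(a) and (8), the function $\pi$ fits $Z$ and the function $\mu$ fits $Y-Zt^*$. Because the libraries are nested, the rule in Step 3 gives
$$
\tilde\pi\in\Pi_j,\qquad\tilde\mu_{t^*}\in\mathcal M_k. \tag{9}
$$
For each $t$ whose fit exists, define
$$
\Delta=\pi-\tilde\pi,\qquad w_t=\mu-\tilde\mu_t+\pi(t^*-t).
$$
Combining (4), Lemma 6.1(a) and (8) shows that $\Delta$ and $w_t$ are calibrated on every block.

**Lemma 6.3.** *Suppose $\tilde\mu_t\in\mathcal M_k$, and put $b_N=\Psi(N)+K/N$. At least one of*
$$
\big|\mathbb P_{2,B}[\Delta(\mu-\tilde\mu_t)g]\big|\qquad\text{and}\qquad\big|\mathbb P_{2,B}[\Delta w_tg]\big|
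$$
*is at most $C\lambda_B\big(b_N+\sqrt{b_N}\,\|t^*-t\|_B\big)$.*

*Proof.* Write $m_\pi=m_{\Pi_j}$, $m_\mu=m_{\mathcal M_k}$ and $h=\|t^*-t\|_B$. Apply (6) with $(w,f)=(\Delta,\Delta)$, and then with $(w,f)=(w_t,\mu-\tilde\mu_t)$. This gives
$$
\|\Delta\|_B\le C\sigma_{m_\pi},\qquad\|\mu-\tilde\mu_t\|_B+\|w_t\|_B\le C(\sigma_{m_\mu}+h). \tag{10}
$$

Let $m_0=\min(m_\pi,m_\mu)$ and $m_1=\max(m_\pi,m_\mu)$. Let $\eta=\beta$ if $m_\mu\le m_\pi$, and let $\eta=\alpha$ otherwise. We claim that
$$
\sigma_{m_0}^2+\sum_{m_0\le m<m_1}\sigma_m\eta_m+\sigma_{m_1}\eta_{m_1}\le Cb_N. \tag{11}
$$
We treat the three terms in turn.

- If $m_0=K$, then $\sigma_{m_0}^2=K/N$. Otherwise both profiles exceed $\sigma_m$ at $m=m_0/2$, so that term of $\Psi(N)$ equals $\sigma_{m_0}^2/2$.
- For $m_0\le m<m_1$, we have $\eta_m\le\sigma_m$, while the other profile exceeds $\sigma_m$. Thus $\sigma_m\eta_m$ is exactly the $m$th term of $\Psi(N)$.
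- The last term is at most $\sigma_{m_0}^2$ if $m_1=m_0$. Otherwise it is at most $\sqrt2\,\sigma_{m_1/2}\eta_{m_1/2}$.

This proves (11).

If $m_\mu\le m_\pi$, apply (7) with $w=\Delta$ and $f=\mu-\tilde\mu_t$. If $m_\pi<m_\mu$, apply it with $w=w_t$ and $f=\Delta$. In either case, (10) and $\eta_{m_1}\le\eta_{m_0}\le\sigma_{m_0}$ bound the braces in (7) by a constant times the sum of the left side of (11) and $\sigma_{m_0}h$. The result follows from (11). ∎

### 6.3 Error at one resolution

**Lemma 6.4.** *The constants $\Lambda_1$ and $\Lambda_2$ can be chosen so that the following holds on the event of Lemma 6.1. For every $K\in\mathcal K$ with $\tau\in\mathcal T^{(K)}$ and $r_\nu\le\epsilon_K$,*
$$
\|\hat t_K-\tau\|\le\Lambda_2\epsilon_K.
$$

*Proof.* Write $\epsilon=\epsilon_K$, and fix $g\in\mathcal G$. Each block is at most twice as large as the group preceding it. Every pair in that preceding group has a value of $|g|$ at least $\lambda_B$. Therefore
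$$
\sum_B\frac N\nu\,\lambda_B^2\le4\|g\|^2. \tag{12}
$$
The block sizes are distinct dyadic numbers, each at least $K$. By Cauchy–Schwarz and (12),
$$
\sum_B\frac N\nu\,\lambda_Bb_N\le2\|g\|\Big\{r_\nu+\Big(\sum_B\frac{K^2}{\nu N}\Big)^{1/2}\Big\}\le5\epsilon\|g\|. \tag{13}
$$
The head contains $K$ pairs, and $|\Delta(\mu-\tilde\mu_t)|\le1$. Its contribution to $\mathbb P_2[\Delta(\mu-\tilde\mu_t)g]$ is therefore at most $\sqrt2\,\epsilon\|g\|$ in absolute value. Finally, replacing $\tau$ by $t^*$ in (5) changes $\bar T(t,g)$ by at most $4\epsilon\|g\|$.

*The candidate $t^*$ is accepted.* For $t=t^*$, the two expressions in Lemma 6.3 coincide. Using (9), sum that lemma over the blocks and apply (13) and the two preceding bounds. This gives $|\bar T(t^*,g)|\le C\epsilon\|g\|$. By Lemma 6.1(c), $t^*$ is accepted once $\Lambda_1$ is a sufficiently large absolute constant. Fix such a $\Lambda_1$.

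*The selected candidate is close to $t^*$.* Let $t=\hat t_K$ and $g=t^*-t$. Since $t^*$ is accepted, (9) and the rule in Step 4 imply $\tilde\mu_t\in\mathcal M_k$. The key identity is
$$
\pi(1-\tilde\pi)g^2+\Delta(\mu-\tilde\mu_t)g=\pi(1-\pi)g^2+\Delta w_tg. \tag{14}
$$
Both coefficients of $g^2$ are at least $\kappa^2$. On the head, use the left side of (14). On each block, use the side whose second term is controlled by Lemma 6.3. Since $\|g\|_B\le\lambda_B$, we obtain
$$
\bar T(t,g)\ge\kappa^2\,\mathbb P_2g^2-C\epsilon\|g\|-C\sum_B\frac N\nu\,\lambda_B^2\sqrt{b_N}.
$$
Because $\lambda_B\le2$, for every $\theta>0$ we have
$$
\lambda_B^2\sqrt{b_N}\le\theta\lambda_B^2+\frac{\lambda_Bb_N}{2\theta}.
$$
Take $\theta$ to be a sufficiently small absolute multiple of $\kappa^2$. Then (12), (13) and Lemma 6.1(b) give
$$
\bar T(t,g)\ge\tfrac12\kappa^2\|g\|^2-C\kappa^{-2}\epsilon\|g\|.
$$
On the other hand, $t$ is accepted, so $\bar T(t,g)\le(\Lambda_1+20)\epsilon\|g\|$. Hence $\|g\|\le C\kappa^{-4}\epsilon$. Adding $\|t^*-\tau\|\le2\epsilon$ proves the lemma, with $\Lambda_2$ a sufficiently large multiple of $\kappa^{-4}$. ∎

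### 6.4 Proof of Theorem 4.1

Constants may now depend on $\kappa$. The loss $\|\hat\tau-\tau\|_u^2$ never exceeds 4, so we may assume $\kappa n/4\ge8$. Since $\mathbb P(\mathcal S_u)\ge\kappa$, the probability of having fewer than $2\nu$ subset units is at most $e^{-\kappa n/8}$. We condition on the complementary event.

Let $K^*$ be the smallest dyadic number satisfying
$$
K^*\ge\log_2(\nu J),\qquad\epsilon_{K^*}\ge r_\nu,\qquad\gamma_{K^*}\le\epsilon_{K^*}.
$$
If no such number is at most $\nu$, then $r_\nu>1$ or $\log_2(\nu J)>\nu$, and the theorem is immediate. Otherwise $K^*/2$ violates one of the three conditions, so
$$
\epsilon_{K^*}^2\le2\Big\{\frac{\log_2(\nu J)}\nu+r_\nu^2+\delta_\nu^2\Big\}. \tag{15}
$$

Every dyadic $K\in[K^*,\nu]$ belongs to $\mathcal K$ and satisfies the hypotheses of Lemma 6.4. On the event of Lemma 6.1, the triangle inequality shows that $K^*$ passes the test in Step 5. Thus $\hat K\le K^*$, and
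$$
\|\hat\tau-\tau\|\le3\Lambda_2\epsilon_{K^*},\qquad\hat\tau\in\mathcal T^{(K^*)}. \tag{16}
$$

To pass to the population norm, we use Theorem 11.2 of Györfi et al. (2002). For a class $\mathcal F$ bounded in absolute value by $M$, an independent sample of size $k$ from a law $Q$, and $x>0$, it states that
$$
\mathbb P\big\{\exists f\in\mathcal F:\ \|f\|_{L_2(Q)}-2\|f\|_k>x\big\}\le3\,\mathbb E\,\mathcal N_2\Big(\frac{\sqrt2\,x}{24},\mathcal F,X_1^{2k}\Big)\exp\Big(-\frac{kx^2}{288M^2}\Big).
$$
Here $\|\cdot\|_k$ is the empirical norm and $\mathcal N_2$ is the empirical $L_2$ covering number on a sample of size $2k$.

Apply this to the nonrandom class $\mathcal T^{(K^*)}-\tau$, with $M=2$, $k=2\nu$ and $x=34\epsilon_{K^*}$. The covering number is at most $2^{K^*}$, so the probability is at most $3\cdot2^{K^*}e^{-2K^*}\le3/\nu$. Together with (2) and (16), this shows that $\|\hat\tau-\tau\|_u\le C\epsilon_{K^*}$ outside an event of probability $C/n$.

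Finally, $\nu\ge\kappa n/8$, and the definitions give $\delta_\nu^2\le(n/\nu)\delta_n^2$ and $r_\nu^2\le(n/\nu)r_n^2$. Substitution in (15) completes the proof. ∎

### 6.5 Proof of Theorem 3.1

**Upper bound.** For $m\le N\le n$,
$$
\sqrt{N/n}\,\min\big(\alpha_m,\sqrt{m/N}\big)\min\big(\beta_m,\sqrt{m/N}\big)\le\min\big\{\alpha_m\beta_m,\ \alpha_m\sqrt{m/n},\ \beta_m\sqrt{m/n}\big\}\le\Gamma_n.
$$
Each dyadic sum has at most $1+\log_2n$ terms. Hence $r_n\le(1+\log_2n)^{3/2}\Gamma_n$, and Theorem 4.1 with $J=1$ gives the upper bound.

**A mixture bound.** We use the standard second-moment method (Ingster and Suslina, 2003). Fix $m\le n$ and $q\in(0,1]$, and put $M=2^m-1$. Let $X$ be uniform on $[0,1]$, with any further coordinates set to zero. Let $\xi_1,\dots,\xi_M$ be Rademacher functions rescaled to $[0,q)$ and extended by zero.

Given three laws $Q_{-1},Q_0,Q_1$ for $(Z,S,Y)$, let $P_i$ have conditional law $Q_{\xi_i(x)}$ at $X=x$. Let $\bar P$ have conditional law $\bar Q=(Q_1+Q_{-1})/2$ on $[0,q)$ and $Q_0$ elsewhere. Then
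$$
\frac{dP_i}{d\bar P}=1+\xi_i(X)\,\zeta(Z,S,Y),\qquad\zeta=\frac{Q_1-Q_{-1}}{2\bar Q}.
$$
Put $\chi=q\,\mathbb E_{\bar Q}\zeta^2$. The $\xi_i$ are orthogonal and have mean zero, so
$$
\chi^2\Big(\frac1M\sum_iP_i^n,\ \bar P^n\Big)=\frac{(1+\chi)^n-1}{M}.
$$
If $n\chi\le m/4$, this is at most $(e^{m/4}-1)/(2^m-1)\le1/2$. The total variation distance is then less than $1/2$.

Suppose the effect under $\bar P$ is at $L_2[0,1]$ distance at least $s$ from the effect under every $P_i$. By Le Cam's testing argument, every estimator has $L_2[0,1]$ error at least $s/2$ with probability at least $1/4$ under one of these laws. Below, $\mathbb P(U=u\mid X)\ge1/4$ always holds, so the root-mean-square risk in $\|\cdot\|_u$ is at least $s/8$.

**The base law.** Under $Q_0$, let $Z$ be a fair coin toss, take $p_1=2/3$ and $p_0=1/3$, and let $Y$ be Bernoulli with mean $1/2$. Write $\omega_z=Q_0(S=s_z\mid Z=z)\in\{1/3,2/3\}$.

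We perturb the conditional probabilities of $S$ and $Y$ by at most $h\le1/12$. All eight cell probabilities stay bounded away from zero, so $\chi\le C_1qh^2$ for an absolute constant $C_1$. Fix $\theta\le1/12$ with $C_1\theta^2\le1/4$.

Every resulting observed law is compatible with Assumption 1. Given $X$, draw $U=11,10,00$ with probabilities $p_0$, $p_1-p_0$ and $1-p_1$. Draw $Y(z)$ as Bernoulli with mean $\mu_{z,S(z)}(X)$, and draw $Z$ independently. Each of the three stratum probabilities is at least $1/4$.

To check profiles, we use a simple fact. A class of at most $2^m$ functions, all within uniform distance $\eta_m$ of one function, has profile $\eta$. One ball suffices at indices below $m$, and the class covers itself at the other indices.

**The nuisance term.** Suppose $\alpha_m\beta_m>0$, since otherwise this index contributes nothing. Put
$$
h_1=\theta\alpha_m,\qquad h_2=\theta\beta_m,\qquad q=\min\Big\{1,\frac{m}{n\max(\alpha_m,\beta_m)^2}\Big\}.
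$$
For $\xi\in\{-1,0,1\}$, define $Q_\xi$ by
$$
Q_\xi(S=s_0\mid Z=0)=\omega_0+h_1\xi,\qquad Q_\xi(Y=1\mid Z,S)=\tfrac12+h_2\xi,
$$
leaving the other conditional probabilities unchanged. Then $n\chi\le m/4$.

Under $P_i$,
$$
\pi=\frac{\omega_1}{\omega_1+\omega_0+h_1\xi_i},\qquad\mu=\tfrac12+h_2\xi_i,\qquad\tau=0.
$$
Under $\bar P$, averaging the joint probabilities gives
$$
\pi=\frac{\omega_1}{\omega_1+\omega_0},\qquad\mu=\tfrac12+\frac{h_1h_2}{\omega_0}1_{[0,q)},\qquad\tau=-\frac{h_1h_2}{\omega_0}1_{[0,q)}.
$$

Let the three classes consist of the functions just listed. The propensity class has at most $2^m$ members. They lie within $h_1$ of a constant in $[1/3,2/3]$, so they take values in $[1/4,3/4]$. The outcome class has at most $2^m$ members, all within $h_2$ of $1/2$. The effect class has two members and therefore has every profile. Thus the classes have the required profiles and Assumption 2 holds.

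The effects are separated by at least
$$
h_1h_2\sqrt q=\theta^2\min\big\{\alpha_m\beta_m,\ \alpha_m\sqrt{m/n},\ \beta_m\sqrt{m/n}\big\}.
$$
Maximizing over $m$ gives $\mathfrak R_n\ge\theta^2\Gamma_n/8$.

**The oracle term.** Take $q=1$ and $h=\theta\min(\gamma_m,\sqrt{m/n})$. Perturb only the outcome mean in the cell $(Z,S)=(1,s_1)$, setting it to $1/2+h\xi$. Both nuisance classes are singletons. The effect is $h\xi_i$ under $P_i$ and zero under $\bar P$, so the effect class has profile $\gamma$. Again $n\chi\le m/4$, and the separation is $h$. Maximizing over $m$ gives $\mathfrak R_n\ge\theta\delta_n/8$. The larger of the two lower bounds is at least half their sum, which proves the theorem.

**The CATE submodel.** When $S=Z$, use the same constructions on the four cells of $(Z,Y)$. For the nuisance term, set $Q_\xi(Z=0)=1/2+h_1\xi$ and keep the outcome mean $1/2+h_2\xi$. Under $\bar P$ we then have $\pi=1/2$, $\mu=1/2+2h_1h_21_{[0,q)}$ and $\tau=-4h_1h_21_{[0,q)}$. The rest of the argument is unchanged. ∎

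### 6.6 Proofs of the corollaries

**Corollary 3.2.** Balancing $m^{-c}$ and $\sqrt{m/n}$ gives $\delta_n\asymp n^{-c/(1+2c)}$. The quantities $\Gamma_n$ and $r_n$ are symmetric in the nuisance profiles, so assume $a\le b$. Taking $m=\lfloor n^{1/(1+2a)}\rfloor$ gives $\Gamma_n\gtrsim n^{-\rho}$. The lower bound follows from Theorem 3.1.

For the upper bound, the case $b=0$ is immediate because the loss is bounded.

If $0<b<1/2$, then $\rho<1/2$. Split the sum defining $\Psi(N)$ at $\bar m=N^{1/(1+2a)}$. Summing geometric series over dyadic $m$ gives
$$
\Psi(N)\lesssim N^{-1/2}\sum_{m\le\bar m}m^{1/2-b}+\sum_{m>\bar m}m^{-a-b}\lesssim\bar m^{-a-b}=N^{-\rho}.
$$
Consequently, $r_n^2\lesssim n^{-1}\sum_{N\le n}N^{1-2\rho}\lesssim n^{-2\rho}$.

If $b\ge1/2$, then $\rho\ge1/2$ and $\Gamma_n\le Ln^{-1/2}$. Hence $r_n\lesssim n^{-1/2}(\log n)^{3/2}=o(\delta_n)$.

In both cases $(\log n)/n=o(\delta_n^2)$, so Theorem 4.1 gives the stated rate. Comparing the exponents gives (3).

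It remains to treat convex nuisance classes. The oracle lower bound uses singletons, and it dominates when $\max(a,b)\ge1/2$. Otherwise, replace the two finite nuisance classes in Section 6.5 by their convex hulls. This can only increase the minimax risk, so it suffices to check the profiles.

We use Maurey's argument. Consider $2^m$ functions within uniform distance $h$ of a common center. Sampling $k$ of them according to the weights of a convex combination gives an average with expected squared $L_2(Q)$ error at most $h^2/k$. Their hull is thus covered by $2^{mk}$ balls of radius $h/\sqrt k$.

For $m'\ge m$, take $k=\lfloor m'/m\rfloor$, which gives radius at most $h\sqrt{2m/m'}$. With $h=\theta\alpha_m$ and $a\le1/2$, this is at most $\alpha_{m'}$. For $m'<m$, one ball still suffices. The same argument applies to $\beta$. ∎

**Corollary 3.3.** In part (i), the maximum defining $\Gamma_n$ is attained at $m=n$. In part (ii),
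$$
\Gamma_n\le\max_{m\ge1}2^{-m/D}\sqrt{m/n}\le\sqrt{D/n}.
$$
At $m=D$ both profiles are at least $1/2$, so $\Gamma_n\ge\frac14\sqrt{D/n}$. ∎
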